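\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cov}{cov}
\newcommand{\ZZd}{\mathbb{Z}^{d}}
\newcommand{\ep}{\epsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mK}{\mathcal{K}}

\begin{document}

\title[Separated Occurrence Without Mixing]
{Separated Occurrence Without Mixing:\\
Ising and FK Models are Finitely Dependent\\ up to Sprinkling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that between two Ising measures whose external fields differ by $\ep$ there
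lies, in the stochastic order, an increasing block factor of independent variables.
This holds on every subset of $\ZZd$, at every temperature and field, and the range of
the block factor is $O(\ep^{-1}\log \ep^{-1})$, which is optimal up to the logarithm. A
block factor also lies between the FK measures at $p<p'$. For $d=2$ or $q=2$ this holds
for all $p<p'$. For other $q\geq 1$ it holds unless both parameters lie between the
critical point and the slab threshold, which are conjectured to coincide. As a
consequence the van den Berg--Kesten inequality holds for these models in the form
$P_p(A\circ_r B)\leq P_{p'}(A)P_{p'}(B)$, for all increasing events, with a separation
$r$ that depends neither on the events nor on the size of the region where they occur.
Critical points and points of phase coexistence are included.
\end{abstract}
\maketitle

\section{Introduction and Preliminaries} \label{S:intro}

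The problem and the results are described first in loose terms, with definitions
postponed to the end of the section. For independent percolation, van den Berg and
Kesten \cite{vdBK} proved that
\begin{equation} \label{E:BK}
  P(A\circ B)\leq P(A)P(B)
\end{equation}
for increasing events $A$ and $B$. Here $A\circ B$ is the event that $A$ and $B$ occur
on disjoint sets of bonds, and the force of the inequality is that these sets may be
random. Reimer \cite{Re} removed the assumption of monotonicity. The companion of
(\ref{E:BK}), the Harris--FKG inequality, extends to the Ising model and to the
Fortuin--Kasteleyn (FK) random cluster model with $q\geq1$. Inequality (\ref{E:BK}) does
not: it fails even when each event concerns a single spin or bond.

Several substitutes are known. Grimmett \cite{Gr95} proved a version for the FK model in
which one factor on the right is computed for independent percolation. Van den Berg and
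Gandolfi \cite{vdBG} proved one for the Ising model in which the two events must occur
on different clusters. Closest to our subject is the work of Alexander \cite{Al}, who
introduced the event $A\circ_r B$ that $A$ and $B$ occur on random sets at distance at
least $r$. He proved the \emph{separated-occurrence inequality}
\begin{equation} \label{E:Alex}
  P(A\circ_r B)\leq (1+Ce^{-cr})P(A)P(B)
\end{equation}
for monotone events in FK and Ising models satisfying hypotheses of exponential decay.
One of the events must be confined to a fixed region, and $r$ must be at least a
constant times the logarithm of its diameter.

Both restrictions come with the form of (\ref{E:Alex}). Applied to single spins, the
inequality forces exponential decay of correlations, so it cannot hold at the critical
point of the Ising model. And if $r$ is fixed while both events are allowed to be large,
then in general no constant factor will do; see Proposition \ref{P:optimal}.

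We show that both restrictions disappear when the error is charged to the parameter of
the model. Such a small change of parameter is usually called \emph{sprinkling}. For the
Ising model $\mu_h$ with inverse temperature $\beta$ and external field $h$, we prove
that
\begin{equation} \label{E:IsingBK}
  \mu_h(A\circ_r B)\leq \mu_{h+\ep}(A)\,\mu_{h+\ep}(B),
  \qquad \ep = C\beta\,\frac{\log r}{r},
\end{equation}
for all increasing $A$ and $B$. The constant $C$ depends only on the dimension. The
temperature, the field, the domain and the boundary condition are arbitrary. For the FK
model $\phi_p$ we prove that given $p<p'$ there is an $r$ with
\begin{equation} \label{E:FKBK}
  \phi_p(A\circ_r B)\leq \phi_{p'}(A)\,\phi_{p'}(B)
\end{equation}
for all increasing $A$ and $B$. In the plane, and for $q=2$ in every dimension, there is
no condition on $p$ and $p'$. In the remaining cases we must exclude the possibility
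that both lie between the critical point and the slab threshold. These inequalities do
not contain (\ref{E:Alex}), which needs no change of parameter where it applies.

Behind (\ref{E:IsingBK}) and (\ref{E:FKBK}) is a structural fact, which is our main
result. There is a measure $\nu$, obtained from independent variables by an increasing
map of bounded range, such that
\begin{equation} \label{E:sandwich}
  \mu_h\preceq\nu\preceq\mu_{h+\ep}
\end{equation}
in the stochastic order, and likewise for the FK model. Thus for monotone events,
however many spins they involve and however small their probability, the model can be
replaced by a finitely dependent one at the price of sprinkling and with no error term.
Without sprinkling the situation is quite different. Van den Berg and Steif \cite{vdBS}
showed that the plus phase at low temperature is not even a finitary factor of an i.i.d.\
field.

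Sprinkling has been used to overcome strong correlations in other models. Decoupling
inequalities for events on fixed distant sets, with sprinkling and an additive error,
are known for random interlacements \cite{Sz} and gradient fields \cite{Ro}, among
others. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} compared connection
probabilities for the Gaussian free field with those for a finite-range truncation. We
know of no earlier comparison of the type (\ref{E:sandwich}) for Ising or FK models near
or below the critical temperature. The ideas we borrow are credited in Section
\ref{S:proofs} where they are used.

We now give the definitions. Throughout, $d\geq2$ and $\dist$ is the distance given by
the supremum norm. A \emph{site} is a point of $\ZZd$, and a \emph{bond} is a pair of
nearest-neighbor sites, which we identify with its midpoint. Let $\Gamma$ be a finite or
infinite set of sites, or of bonds. Configurations are elements of $\{0,1\}^\Gamma$,
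ordered coordinatewise, and $|\omega|$ is the number of 1's in $\omega$. For a function
$f$ of the configuration, $\nabla_x f$ is its value with $\omega_x=1$ minus its value
with $\omega_x=0$. We call $f$ \emph{supermodular} if every $\nabla_xf$ is increasing.
We write $P\preceq P'$ if $P(A)\leq P'(A)$ for all increasing events $A$. By Strassen's
theorem this is equivalent to the existence of an ordered coupling.

An event $A$ \emph{occurs on} $\Theta\subset\Gamma$ in $\omega$ if every configuration
agreeing with $\omega$ on $\Theta$ belongs to $A$. Events $A_1,\dots,A_k$ \emph{occur at
separation} $r$ in $\omega$ if they occur on finite sets $\Theta_1,\dots,\Theta_k$ with
$\dist(\Theta_i,\Theta_j)\geq r$ for $i\neq j$. This event is written
$A_1\circ_r\cdots\circ_rA_k$. It is increasing if all the $A_i$ are increasing, and
decreasing if all are decreasing.

\begin{definition} \label{D:block}
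Attach to each point of $\Gamma$ finitely many random variables, each taking finitely
many real values, and all independent. Suppose that for each $x\in\Gamma$,
$X_x\in\{0,1\}$ is an increasing function of the variables attached to points within
distance $\rho$ of $x$. The law of $(X_x)_{x\in\Gamma}$ is called a \emph{monotone block
factor of range} $\rho$.
\end{definition}

Under such a measure, the configurations on sets at distance more than $2\rho$ are
independent. Constants $c_1,c_2,\dots$ are positive and finite, and depend only on $d$
unless other parameters are indicated.

\section{Specific Models} \label{S:models}

For a strictly positive measure on $\{0,1\}^Q$, $Q$ finite, the \emph{local field} $g_x$
at $x$ is the logarithm of the conditional odds that $\omega_x=1$, given the other
coordinates. We use \emph{Holley's criterion} \cite[Theorem 4.8]{GHM}: if $P,P'$ have
local fields with $g_x(\omega)\leq g'_x(\omega')$ whenever $\omega\leq\omega'$, then
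$P\preceq P'$. A measure with increasing local fields satisfies the FKG inequality, and
its conditional law given some of the coordinates increases with those coordinates.

Let $R$ be a positive integer and $K>0$. A \emph{ferromagnetic interaction of range $R$
and strength $K$} on $\Gamma$ is a family $\Phi=(\Phi_X)$, indexed by the sets
$X\subset\Gamma$ with $\diam X\leq R$, with the following properties. Each $\Phi_X$ is a
supermodular function of the configuration on $X$, and the functions
$g_x=\sum_{X\ni x}\nabla_x\Phi_X$ satisfy
\[
  \sup g_x-\inf g_x\leq K\qquad\text{for all }x\in\Gamma.
\]
No translation invariance is assumed, and the single-point terms are unrestricted. For
finite $Q\subset\Gamma$ and a configuration $\xi$ outside $Q$, let $\mu_Q^\xi$ be the
measure on $\{0,1\}^Q$ with weights $e^{W(\sigma)}$, where
\[
  W(\sigma)=\sum_{X\cap Q\neq\emptyset}\Phi_X(\sigma\xi)
\]
and $\sigma\xi$ is the combined configuration. Its local fields are the $g_x$. A
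\emph{Gibbs measure} for $\Phi$ is a measure on $\{0,1\}^\Gamma$ having the $\mu_Q^\xi$
as conditional laws. One such measure, the \emph{plus state}, is the limit as
$Q\uparrow\Gamma$ with $\xi\equiv1$. We write $\Phi+\ep$ for the interaction obtained by
adding $\ep\sigma_x$ to each single-point term.

The \emph{Ising model} on $\Gamma\subset\ZZd$ has spins $\pm1$ and weights
\begin{equation} \label{E:Ising}
  \exp\Bigl(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Bigr),
\end{equation}
where the first sum is over bonds and $0\leq J_{xy}\leq\beta$. The fields $h=(h_x)$ are
arbitrary, so a boundary condition outside $\Gamma$ can be absorbed into them. After
relabeling the spins, this is a ferromagnetic interaction of range 1 and strength
$8d\beta$. Replacing $h$ by $h+\ep$ replaces $\Phi$ by $\Phi+2\ep$.

For the \emph{FK model} fix $q\geq1$. We use $p\in(0,1)$ and $\lambda=\log(p/(1-p))$
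interchangeably as the parameter. A bond $e$ is \emph{open} if $\omega_e=1$, and a
\emph{cluster} is the set of sites of a connected component of the open graph. For a
finite $S\subset\ZZd$ let $\mB(S)$ be the set of bonds with both endpoints in $S$. The
\emph{free} measure $\phi^0_{S,p}$ on $\{0,1\}^{\mB(S)}$ has weights
$e^{\lambda|\omega|}q^{k(\omega)}$, where $k(\omega)$ is the number of clusters. Let
$\Lambda_N=\{-N,\dots,N\}^d$ and $\partial\Lambda_N=\Lambda_N\setminus\Lambda_{N-1}$.
For the \emph{wired} measure $\phi^1_{\Lambda_N,p}$, only clusters disjoint from
$\partial\Lambda_N$ are counted. The local field at $e$ equals $\lambda$ if the
endpoints of $e$ are joined without using $e$, or, in the wired case, if both are so
joined to the boundary. Otherwise it equals $\lambda-\log q$. As $N\to\infty$ the
measures converge to limits $\phi^0_p\preceq\phi^1_p$, which increase with $p$ and have
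a common percolation threshold $p_c$. See \cite{Gr06} for all of this.

We need the following known results.
\begin{itemize}
\item[(F1)] If $p<p'$ then $\phi^1_p\preceq\phi^0_{p'}$. Indeed the two limits coincide
for all but countably many values of the parameter \cite[Chapter 4]{Gr06}.
\item[(F2)] If $p<p_c$ then $\phi^1_{\Lambda_N,p}(0\lra\partial\Lambda_N)\leq e^{-cN}$
for some $c>0$ and all $N$ \cite[Theorem 1.2]{DRT}.
\item[(F3)] If $d=2$ then $p_c=\sqrt q/(1+\sqrt q)$ \cite{BD}. Consequently the planar
dual of a wired measure with $p>p_c$ is a free measure with a parameter below $p_c$.
\end{itemize}

For $d\geq3$ let $S(L,N)=\{0,\dots,L-1\}\times\{-N,\dots,N\}^{d-1}$. Its \emph{rim} is
the set of its sites $x$ having $|x_i|=N$ for some $i\geq2$. The \emph{slab threshold}
$p_s$ is the infimum of those $p$ for which there exist $L$ and $\alpha>0$ with
\begin{equation} \label{E:slab}
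  \phi^0_{S(L,N),p}(x\lra\text{the rim})\geq\alpha
  \qquad\text{for all }N\text{ and all }x\in S(L,N).
\end{equation}
It lies between $p_c$ and the threshold introduced by Pisztora \cite{Pi}. The equality
$p_s=p_c$ is a theorem for $q=1$ \cite{GM} and for $q=2$ \cite{Bo}, and is conjectured
for all $q\geq1$; see \cite[Section 5.7]{Gr06}. For $d=2$ we simply define $p_s=p_c$.

\section{Statements of Main Theorems} \label{S:main}

The proofs are collected in Section \ref{S:proofs}. We start with finite-range
ferromagnets.

\begin{theorem} \label{T:spin}
Let $\Phi$ be a ferromagnetic interaction of range $R$ and strength $K$ on a set
$\Gamma$ of sites or bonds of $\ZZd$, and let $0<\ep\leq K$. There is a monotone block
factor $\nu$ of range at most
\[
  c_1\,\frac{RK}{\ep}\,\log\frac{2RK}{\ep}
\]
such that $\mu\preceq\nu\preceq\mu'$ for every Gibbs measure $\mu$ for $\Phi$ and every
Gibbs measure $\mu'$ for $\Phi+\ep$.
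\end{theorem}

For $\ep\geq K$ one can take for $\nu$ the product measure with local fields $\sup g_x$.
The block factor we construct is explicit: start from the all-1 configuration and
perform $3^d$ rounds of resampling in cubes. It is periodic when $\Phi$ is translation
invariant.

The FK model is not covered by Theorem \ref{T:spin}, since its local field can depend on
bonds arbitrarily far away. Nonetheless we have the following.

\begin{theorem} \label{T:FK}
Let $d\geq2$, $q\geq1$ and $0<p<p'<1$, and suppose that $p<p_c$ or $p'>p_s$. There is a
monotone block factor $\nu$ on the bonds of $\ZZd$ such that
\[
  \phi^1_p\preceq\nu\preceq\phi^0_{p'}.
\]
If $p\notin[p_c,p_s]$, its range can be taken to be at most $c_2(p'-p)^{-6}$, where
$c_2=c_2(d,q,p)$.
\end{theorem}

\begin{remark} \label{R:slab}
When $p_s=p_c$, every pair $p<p'$ satisfies the hypothesis. So the theorem holds for all
$p<p'$, including $p=p_c$ and $p'=p_c$, if $d=2$ or if $q\in\{1,2\}$. For $d\geq3$ and
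other $q$, we do not prove it in the case $p_c\leq p<p'\leq p_s$. Conjecturally there
are no such pairs.
\end{remark}

The next two theorems are the separated-occurrence inequalities. Unlike in
(\ref{E:Alex}), none of the events is confined to a bounded region, and their number is
arbitrary.

\begin{theorem} \label{T:IsingBK}
Consider the Ising model (\ref{E:Ising}) on any $\Gamma\subset\ZZd$. Let $r\geq2$ and
$\ep=c_3\beta r^{-1}\log r$, and let $\mu_h,\mu_{h+\ep}$ be any Gibbs measures for the
fields $h$ and $h+\ep$. For all increasing events $A_1,\dots,A_k$,
\[
  \mu_h(A_1\circ_r\cdots\circ_rA_k)\leq\prod_{i=1}^k\mu_{h+\ep}(A_i).
\]
For decreasing events the same holds with the two measures interchanged.
\end{theorem}

\begin{theorem} \label{T:FKBK}
Let $d,q,p,p'$ be as in Theorem \ref{T:FK}. There exists $r=r(d,q,p,p')$ such that for
all increasing events $A_1,\dots,A_k$,
\[
  \phi^1_p(A_1\circ_r\cdots\circ_rA_k)\leq\prod_{i=1}^k\phi^0_{p'}(A_i).
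\]
For decreasing events the same holds with the two measures interchanged. If
$p\notin[p_c,p_s]$, any $r>2c_2(p'-p)^{-6}$ will do.
\end{theorem}

The proof gives more in both cases. The largest number of the $A_i$ that occur at
separation $r$ is stochastically dominated by a sum of independent Bernoulli variables
whose means are the factors on the right.

For events with deterministic locations, the logarithm in Theorem \ref{T:IsingBK} can be
dropped and the geometry of the graph plays no role.

\begin{theorem} \label{T:graph}
Let $\mu_h$ be the Ising measure (\ref{E:Ising}) on an arbitrary finite graph, with
$J_{xy}\geq0$ and $\sum_yJ_{xy}\leq J$ for every $x$. Let $A$ and $B$ be increasing
events which depend on sets of vertices at graph distance at least $r\geq1$. Then
\[
  \mu_h(A\cap B)\leq\mu_{h+J/r}(A)\,\mu_{h+J/r}(B).
\]
\end{theorem}

Finally, sprinkling of order $\beta/r$ is necessary. Let $\mu^-_h$ be the minus state of
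the Ising model on $\ZZd$ with all couplings equal to $\beta$ and constant field $h$.

\begin{proposition} \label{P:optimal}
Let $\beta$ be sufficiently large, depending on $d$. For every integer $r\geq1$ and
every $0\leq\ep\leq\beta/(r+1)$, the ratio
\[
  \frac{\mu^-_{-\ep}(A\circ_rB)}{\mu^-_0(A)\,\mu^-_0(B)}
\]
is unbounded over increasing events $A,B$ which depend on finite sets at distance $r$.
\end{proposition}

So the sprinkling in Theorem \ref{T:graph} has the right order. That in Theorem
\ref{T:IsingBK}, and hence the dependence of the range on $\ep$ in Theorem
\ref{T:spin}, is optimal up to the logarithm.

\section{Proofs} \label{S:proofs}

We prove Theorem \ref{T:spin} first. Its main step is to show that, deep inside a cube,
an increase of the field by $\ep$ outweighs any difference in boundary conditions, for
all increasing events at once. The idea is to take a configuration from each of the two
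measures and to exchange their spins, within a subregion, wherever they are in the wrong
order. This gains $\ep$ for each exchanged spin. It loses at most $K$ for each wrongly
ordered spin along the boundary of the subregion. A similar balance of volume against
surface is used for the random field Ising model in \cite{AP}.

We need a coupling for which the exchange loses no entropy. Let $H$ denote Shannon
entropy. Given configurations $\sigma,\sigma'$ on a finite set $Q$, and
$\Theta\subset Q$, define
\[
  \tau^-[\Theta]=\begin{cases}\sigma\wedge\sigma'&\text{on }\Theta,\\
    \sigma&\text{off }\Theta,\end{cases}
  \qquad
  \tau^+[\Theta]=\begin{cases}\sigma\vee\sigma'&\text{on }\Theta,\\
    \sigma'&\text{off }\Theta.\end{cases}
\]
The following lemma is a localized form of the argument by which Gozlan, Roberto, Samson
and Tetali \cite{GRST} proved the four functions theorem.

\begin{lemma} \label{L:entropy}
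Any two probability measures on $\{0,1\}^Q$ have a coupling $(\sigma,\sigma')$ such that
for every $\Theta\subset Q$,
\begin{align}
  H(\tau^-[\Theta])+H(\tau^+[\Theta])&\geq H(\sigma)+H(\sigma'), \label{E:ent2}\\
  H(\tau^-[Q])+H(\tau^+[\Theta])+H(\tau^+[Q\setminus\Theta])
    &\geq H(\sigma)+2H(\sigma'). \label{E:ent3}
\end{align}
\end{lemma}
\begin{proof}
Number the points of $Q$ and let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$.
Put $\sigma_i=1$ if and only if $U_i\leq a_i$, where $a_i$ is the conditional
probability of a 1 at $i$ under the first measure, given $\sigma_1,\dots,\sigma_{i-1}$.
Define $\sigma'_i$ from the same $U_i$ and the conditional probability $a'_i$ under the
second measure. Let $\eta(a)$ be the entropy of a Bernoulli variable with mean $a$. By
the chain rule, $H(\sigma)=\sum_iE\eta(a_i)$ and $H(\sigma')=\sum_iE\eta(a'_i)$.

Each configuration $\tau$ on the left side of (\ref{E:ent2}) or (\ref{E:ent3}) has
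$\tau_i=1$ if and only if $U_i\leq b_i$, where $b_i$ is one of $a_i$, $a'_i$,
$a_i\wedge a'_i$, $a_i\vee a'_i$. Since conditioning on more reduces entropy,
\[
  H(\tau)\geq\sum_iH(\tau_i\mid U_1,\dots,U_{i-1})=\sum_iE\eta(b_i).
\]
For each $i$, the thresholds $b_i$ are a permutation of $(a_i,a'_i)$ in (\ref{E:ent2}),
and of $(a_i,a'_i,a'_i)$ in (\ref{E:ent3}).
\end{proof}

We combine this with the Gibbs variational principle. Let $\mu$ have weights $e^W$, and
write $Z(A)=\sum_{\sigma\in A}e^{W(\sigma)}$, with $Z$ for the full sum. Every random
configuration $\tau$ with values in $A$ satisfies
\begin{equation} \label{E:var}
  EW(\tau)+H(\tau)\leq\log Z(A),
\end{equation}
with equality when $\tau$ has law $\mu(\cdot\mid A)$.

\begin{proposition} \label{P:cube}
Let $\Phi$ be as in Theorem \ref{T:spin} and let $Q\subset\Gamma$ be finite. Let $\mu$
be the measure on $\{0,1\}^Q$ for $\Phi$ with boundary condition $\xi$, and $\mu'$ the
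measure for $\Phi+\ep$ with boundary condition $\xi'$. Let $n$ be a positive integer with
$(1+\ep/K)^n>2|Q|$, and set
\[
  S=\{y\in\Gamma\setminus Q:\dist(y,Q)\leq R,\ \xi_y>\xi'_y\},\qquad
  T=\{x\in Q:\dist(x,S)>nR\}.
\]
Then $\mu(A)\leq\mu'(A)$ for every increasing event $A$ which depends only on $T$.
\end{proposition}
\begin{proof}
Let $e^W,e^{W'}$ be the weights of $\mu,\mu'$, with partition functions $Z,Z'$. Let
$Q_j=\{x\in Q:\dist(x,S)>jR\}$, so that $Q_0=Q$ and $Q_n=T$. For configurations
$\sigma,\sigma'$ on $Q$ let $D_j=\{x\in Q_j:\sigma_x>\sigma'_x\}$. Write $\tau^\pm_j$ for
$\tau^\pm[Q_j]$. Thus $\tau^-_j$ is $\sigma$ lowered on $D_j$, and $\tau^+_j$ is
$\sigma'$ raised on $D_j$. We claim that for $1\leq j\leq n$,
\begin{equation} \label{E:energy}
  W(\tau^-_j)+W'(\tau^+_j)\geq W(\sigma)+W'(\sigma')
    +\ep|D_j|-K|D_{j-1}\setminus D_j|.
\end{equation}
For a configuration $\zeta$ on $\Gamma$, let $\zeta^0,\zeta^1$ be obtained by setting all
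coordinates in $D_j$ to 0 and to 1 respectively, and put
\[
  F(\zeta)=\sum_{X\cap D_j\neq\emptyset}\bigl(\Phi_X(\zeta^1)-\Phi_X(\zeta^0)\bigr).
\]
Then $W(\sigma)-W(\tau^-_j)=F(\sigma\xi)$ and
$W'(\tau^+_j)-W'(\sigma')=F(\sigma'\xi')+\ep|D_j|$. For $y\notin D_j$ we have
$\nabla_yF(\zeta)=g_y(\zeta^1)-g_y(\zeta^0)$. This lies in $[0,K]$, and vanishes if
$\dist(y,D_j)>R$. Now suppose $y\notin D_j$ is within distance $R$ of $D_j$ and
$(\sigma\xi)_y>(\sigma'\xi')_y$. Then $\dist(y,S)>(j-1)R\geq0$, so $y\notin S$. Hence
$y\in Q$, and in fact $y\in D_{j-1}$. Therefore
$F(\sigma\xi)\leq F(\sigma'\xi')+K|D_{j-1}\setminus D_j|$, which is (\ref{E:energy}).

Suppose that $\mu(A)>\mu'(A)$. Apply Lemma \ref{L:entropy} with $\sigma$ of law
$\mu(\cdot\mid A)$ and $\sigma'$ of law $\mu'$, and let $V_j=E|D_j|$. We have
$\tau^+_j\geq\sigma$ on $T$, so $\tau^+_j\in A$. Take expectations in (\ref{E:energy}),
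add (\ref{E:ent2}), and apply (\ref{E:var}) to all four configurations. This gives
\[
  \log Z+\log Z'(A)\geq\log Z(A)+\log Z'+\ep V_j-K(V_{j-1}-V_j).
\]
Since $\mu'(A)<\mu(A)$, it follows that $(K+\ep)V_j\leq KV_{j-1}$. Hence
\begin{equation} \label{E:half}
  \Pr(\sigma\in A,\ \sigma'\notin A)\leq V_n\leq(1+\ep/K)^{-n}|Q|<\tfrac12 .
\end{equation}
The left side equals $1-\mu'(A)$, so $\mu'(A)>1/2$.

Now repeat the argument with $\sigma$ of law $\mu$ and $\sigma'$ of law
$\mu'(\cdot\mid A^c)$. This time $\tau^-_j\leq\sigma'$ on $T$, so $\tau^-_j\in A^c$, and
\[
  \log Z(A^c)+\log Z'\geq\log Z+\log Z'(A^c)+\ep V_j-K(V_{j-1}-V_j).
\]
Since $\mu(A^c)<\mu'(A^c)$, we again obtain (\ref{E:half}). Its left side now equals
$\mu(A)$. Thus $\mu(A)<1/2<\mu'(A)$, a contradiction.
\end{proof}

Proposition \ref{P:cube} gives exact domination, and it allows the boundary conditions
to be wrongly ordered on any part of the boundary. For these reasons finitely many
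rounds of the usual monotone block dynamics \cite{MO} will suffice.

\begin{proof}[Proof of Theorem \ref{T:spin}]
Put $\chi=3^d$ and
\[
  n=\Bigl\lceil c_4\frac K\ep\log\frac{2RK}\ep\Bigr\rceil,\qquad s=2\chi nR .
\]
Consider the cubes $Q(z)=\{x\in\Gamma:\dist(x,sz)\leq s\}$ for $z\in\ZZd$. Each has at
most $d(2s+1)^d$ points. Since $\log(1+\ep/K)\geq\ep/2K$, we can choose $c_4$ so that
$(1+\ep/K)^n>2|Q(z)|$ for all $z$. Sort the cubes into $\chi$ classes according to $z$
modulo 3. Distinct cubes of one class are at distance at least $s>R$.

In \emph{round} $j$, $1\leq j\leq\chi$, every cube of class $j$ is resampled,
independently, from the measure $\mu_Q^\xi$ with $\xi$ the current configuration outside
it. Each round preserves every Gibbs measure for $\Phi$. Let $X^j$ be the configuration
after round $j$, starting from $X^0\equiv1$, and let $\nu$ be the law of $X^\chi$.

To resample a cube, visit its points in a fixed order. Assign 1 to $x$ if a new uniform
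variable attached to $x$ exceeds the conditional probability of a 0 at $x$, given $\xi$
and the points already visited. The result is increasing in $\xi$ and in the uniform
variables. Each uniform variable is compared with only finitely many possible
thresholds, so it can be replaced by a variable with finitely many values. Hence $\nu$
is a monotone block factor of range at most $\chi(2s+R)$, which satisfies the stated
bound. Running the same rounds, with the same variables, from a configuration of law
$\mu$ shows that $\mu\preceq\nu$.

Let $Y^0$ have law $\mu'$ and let $Y^j$ evolve by the rounds for $\Phi+\ep$, so that
every $Y^j$ has law $\mu'$. We couple the two evolutions. In round $j$, for each cube $Q$
of class $j$, apply Proposition \ref{P:cube} with the boundary conditions $X^{j-1}$ and
$Y^{j-1}$. It allows us to couple the two resamplings of $Q$ so that $X^j\leq Y^j$ on
the corresponding set $T$. We do this independently in different cubes.

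Let $\Delta_j=\{x:X^j_x>Y^j_x\}$. Every $x\in\Delta_j$ is within distance $nR$ of a point
of $\Delta_{j-1}$ which lies in no cube of class $j$. Indeed, if $x$ lies in no such cube
we can take $x$ itself. If $x$ lies in the cube $Q$, then $x\notin T$ and we can take a
point of the corresponding set $S$, which meets no cube of class $j$.

Suppose $x_\chi\in\Delta_\chi$. Going backward we find points
$x_{\chi-1},\dots,x_0$ such that $\dist(x_j,x_{j-1})\leq nR$ and $x_{j-1}$ lies in no
cube of class $j$. All of these points are within distance $\chi nR=s/2$ of $x_\chi$,
and $x_\chi$ is within distance $s/2$ of some $sz$. So they all lie in $Q(z)$. Taking $j$
to be the class of $Q(z)$ gives a contradiction. Thus $X^\chi\leq Y^\chi$, and
$\nu\preceq\mu'$.
\end{proof}

We turn to the FK model. The plan is to approximate it by a finite-range ferromagnet, in
which large clusters receive less than the full weight $q$, and then to apply Theorem
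\ref{T:spin}. The local fields of the approximation will not be uniformly close to those
of the FK model, so Holley's criterion gives the comparison in one direction only. For
the other direction we restore the weight of large clusters one scale at a time, and pay
for each scale with a small increase of $p$. Trading one parameter for another through a
differential inequality goes back to \cite{AG}, and a multiscale version appears in
\cite{DGRS}.

For a finite connected $C\subset\ZZd$, let $\ell_i(C)$ be the number of values taken on
$C$ by the $i$th coordinate, and let $\ell(C)=\max_i\ell_i(C)$. For $n\geq2$ put
\[
  w_n(C)=\prod_{i=1}^d\Bigl(1-\frac{\ell_i(C)}n\Bigr)^+ .
\]
For infinite $C$ put $\ell(C)=\infty$ and $w_n(C)=0$. Then $w_n(C)$ decreases in $C$,
increases in $n$, and is at least $1-d\ell(C)/n$.

An \emph{$n$-cube} is a set $Q=z+\{0,\dots,n\}^d$, with \emph{interior}
$z+\{1,\dots,n-1\}^d$. The number of $n$-cubes whose interior contains $C$ is
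$n^dw_n(C)$. Let $k_Q(\omega)$ be the number of clusters contained in the interior of
$Q$. It depends only on $\mB(Q)$. It is supermodular, being one less than the number of
components of the open graph in $Q$ with all boundary sites identified. Formally, let
\begin{equation} \label{E:kn}
  k_n(\omega)=\sum_{\text{clusters }C}w_n(C)=n^{-d}\sum_{Q}k_Q(\omega).
\end{equation}

The increments $\nabla_ek_n$ are finite sums, and we compute them in the configuration
with $e$ closed. If the endpoints of $e$ lie in the same cluster, or both lie in
infinite clusters, then $\nabla_ek_n=0$. Otherwise they lie in different clusters $C$
and $C'$, with $C$ finite, say. In this case $-n^d\nabla_ek_n$ is the number of
$n$-cubes whose interior contains $C$ or $C'$. At most $n^d$ cubes have an endpoint of
$e$ in their interior, so
\begin{equation} \label{E:incr}
  -1\leq\nabla_ek_n\leq-w_n(C).
\end{equation}
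Hence the terms $\lambda\omega_e$ and $n^{-d}(\log q)k_Q$ form a ferromagnetic
interaction $\Phi^{n,\lambda}$ of range $n$ and strength $1+\log q$.

Fix $\Lambda=\Lambda_N$, and regard all bonds outside $\mB(\Lambda)$ as open. The finite
clusters are then exactly the clusters in $\Lambda$ disjoint from $\partial\Lambda$, and
the sums in (\ref{E:kn}) are finite. Let $\psi^n_\lambda$ be the measure on
$\{0,1\}^{\mB(\Lambda)}$ with weights $e^{\lambda|\omega|}q^{k_n(\omega)}$. This is the
measure for $\Phi^{n,\lambda}$ with boundary condition 1.

Let $I$ be a compact interval of values of $\lambda$, such that the corresponding values
of $p$ are all below $p_c$ or all above $p_s$. From here to the end of the proof of
Proposition \ref{P:FKapprox}, constants and the meaning of ``$n$ large'' may depend on
$d$, $q$ and $I$, but never on $N$.

\begin{proposition} \label{P:FKapprox}
If $n$ is large and $[\lambda,\lambda+c_5n^{-1/4}]\subset I$, then
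\[
  \phi^1_{\Lambda,\lambda}\preceq\psi^n_\lambda
  \preceq\phi^1_{\Lambda,\lambda+c_5n^{-1/4}} .
\]
\end{proposition}

For the proof we interpolate between the scales $n$ and $2n$. Let
\[
  v=w_{2n}-w_n,\qquad G=k_{2n}-k_n=\sum_{\text{clusters }C}v(C).
\]
We have
\begin{equation} \label{E:v}
  0\leq v(C)\leq\min\bigl(1,d\ell(C)/n\bigr),\qquad
  v(C)=0\ \text{ if }\ell(C)\geq2n.
\end{equation}
For $t\in[0,1]$ let $\psi_{t,\lambda}$ have weights
$e^{\lambda|\omega|}q^{k_{2n}-tG}$. Then $\psi_{0,\lambda}=\psi^{2n}_\lambda$ and
$\psi_{1,\lambda}=\psi^n_\lambda$. The exponent of $q$ is a convex combination of $k_n$
and $k_{2n}$. So the local fields of $\psi_{t,\lambda}$ are increasing, lie in
$[\lambda-\log q,\lambda]$, and are at least those of $\phi^1_{\Lambda,\lambda}$. By
Holley's criterion,
\begin{equation} \label{E:easy}
  \phi^1_{\Lambda,\lambda}\preceq\psi_{t,\lambda}.
\end{equation}
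Write $m=\lceil\sqrt n\,\rceil$, and let $C_x$ be the cluster of $x$. The next lemma is
the only place where the hypothesis on $I$ is used.

\begin{lemma} \label{L:clusters}
For large $n$ and all $t\in[0,1]$, $\lambda\in I$ and $x\in\Lambda$,
\[
  \psi_{t,\lambda}\bigl(m\leq\ell(C_x)<2n\bigr)\leq e^{-c_6\sqrt n}.
\]
\end{lemma}
\begin{proof}
Write $\psi=\psi_{t,\lambda}$. On the event in question, $C_x$ is finite and contains a
site at distance at least $j=\lfloor(m-1)/2\rfloor$ from $x$.

\emph{Case 1: $I$ is below $p_c$.} Fix $\lambda_1>\max I$, still below $p_c$, and let
$B=x+\Lambda_j$. Condition on the set $\mK$ of sites in infinite clusters; we may assume
$x\notin\mK$. Let $\mF$ be the set of bonds in $\mB(B)$ with no endpoint in $\mK$, and
condition also on all bonds outside $\mF$. Changing bonds in $\mF$ does not change
$\mK$, so the conditional law on $\mF$ has the same local fields as $\psi$.

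We compare this law with $\phi^1_{B,\lambda_1}$, conditioned on arbitrary states for the
bonds outside $\mF$. Let $\omega\leq\omega'$ be configurations on $\mF$ for the two
measures, and let $e\in\mF$. If the FK local field at $e$ in $\omega'$ is $\lambda_1$,
it exceeds that of $\psi$. Otherwise $e$ has an endpoint which is joined, in $\omega'$
with $e$ closed, neither to $\partial B$ nor to the other endpoint. The same is then
true in $\omega$, since all bonds between $\mK$ and its complement are closed. So the
cluster $C$ of this endpoint has $\ell(C)\leq m$. By (\ref{E:incr}) the local field of
$\psi$ is at most
\[
  \lambda-(1-dm/n)\log q\leq\lambda_1-\log q
\]
for large $n$. Thus Holley's criterion applies. The event in question requires an open
path in $\mF$ from $x$ to $\partial B$, so (F2) gives the bound.

\emph{Case 2: $I$ is above $p_s$ and $d=2$.} The cluster $C_x$ is surrounded by a circuit
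of dual bonds crossing closed bonds. This circuit has diameter at least $m$ and lies
within distance $2n$ of $x$. The existence of such a circuit is a decreasing event, so by
(\ref{E:easy}) we may bound its probability under $\phi^1_{\Lambda,\min I}$. By (F3) the
dual of this measure is a subcritical free measure. Applying (F2) at each of the
$O(n^2)$ nearby dual sites gives the bound.

\emph{Case 3: $I$ is above $p_s$ and $d\geq3$.} We use the slab-crossing argument of
\cite{CCN}. Take $L$ and $\alpha$ as in (\ref{E:slab}) for the parameter $\min I$. At the
cost of a factor $2d$ we may suppose that $C_x$ reaches the hyperplane
$\{y_1=x_1+j\}$. For $i\geq1$ let $\mB_i$ be the set of bonds of $\mB(\Lambda)$ with an
endpoint in $\{y_1<x_1+iL\}$. Let $E_i$ be the event that, using open bonds of $\mB_i$,
the site $x$ is joined to $\{y_1=x_1+iL\}$ but not to $\partial\Lambda$. These events
decrease in $i$, and the event in question implies $E_{\lfloor j/L\rfloor}$.

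Suppose $E_{i+1}$ is nonempty. Then
$S_i=\{y\in\Lambda:x_1+iL\leq y_1<x_1+(i+1)L\}$ is a translate of $S(L,N)$ whose rim lies
in $\partial\Lambda$. Its bonds belong to $\mB_{i+1}\setminus\mB_i$. By Holley's
criterion, their law given all other bonds dominates $\phi^0_{S_i,\min I}$. On $E_i$ the
bonds of $\mB_i$ join $x$ to some site of $S_i$. With conditional probability at least
$\alpha$, that site is joined within $S_i$ to the rim, and then $E_{i+1}$ fails. Hence
$\psi(E_{i+1})\leq(1-\alpha)\psi(E_i)$, and the bound follows.
\end{proof}

The next lemma says that, for every increasing event, a change of $t$ has much less
effect than an equal change of $\lambda$. Because the measure has increasing local
fields, it is enough to check this for events in a box of size comparable to $n$. There
the rarity of large finite clusters can be used.

\begin{lemma} \label{L:cov}
For large $n$, all $t\in[0,1]$ and $\lambda\in I$, and every increasing event $A$, the
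covariances under $\psi_{t,\lambda}$ satisfy
\[
  -\cov(1_A,G)\leq3\cdot6^d\,n^{-1/4}\cov(1_A,|\omega|).
\]
\end{lemma}
\begin{proof}
Write $\psi=\psi_{t,\lambda}$. For $z\in\ZZd$, call a finite cluster a \emph{$z$-cluster}
if its lexicographically first site lies in $nz+[0,n)^d$. Let $G_z$ be the sum of $v(C)$
over the $z$-clusters. Then $G=\sum_zG_z$ and $0\leq G_z\leq n^d$. By (\ref{E:v}), $G_z$
depends only on the set $\mB_z$ of bonds of $\mB(\Lambda)$ in $nz+[-2n,3n]^d$. Each bond
belongs to at most $6^d$ of these sets. Let $N_z$ be the number of open bonds in
$\mB_z$. By the FKG inequality $\cov(1_A,\omega_e)\geq0$ for all $e$, so it suffices to
prove that
\begin{equation} \label{E:local}
  -\cov(1_A,G_z)\leq3n^{-1/4}\cov(1_A,N_z)\qquad\text{for each }z.
\end{equation}
Neither side changes if $1_A$ is replaced by $f=\psi(A\mid\omega_{\mB_z})$. This function
is increasing, and $f=\int_0^11_{\{f>u\}}\,du$. We may therefore assume that $A$ depends
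only on $\mB_z$, and that $0<\psi(A)<1$.

Let $s=\lfloor n^{1/4}\rfloor$. Call $\omega$ \emph{good} if no configuration obtained
from it by closing at most $s$ bonds of $\mB_z$ has a $z$-cluster $C$ with
$m\leq\ell(C)<2n$. We estimate the probability of being good by a familiar surgery;
compare \cite{Pe}. Each bond is closed with conditional probability at least some
$c_7>0$. So for a fixed set of at most $s$ bonds, the probability that closing them
produces a configuration in a given event $E$ is at most $c_7^{-s}\psi(E)$. By Lemma
\ref{L:clusters}, for large $n$,
\begin{equation} \label{E:good}
  \psi(\omega\text{ is not good})\leq(|\mB_z|+1)^s\,c_7^{-s}\,n^de^{-c_6\sqrt n}
  \leq n^{-d-1}.
\end{equation}

Let $\omega$ be good, let $\omega'$ be comparable to $\omega$, and let $U$ be the set of
bonds of $\mB_z$ where the two differ. We claim that for large $n$,
\begin{equation} \label{E:lip}
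\begin{aligned}
  G_z(\omega)-G_z(\omega')&\leq2n^{-1/4}|U|&&\text{if }\omega'\geq\omega,\\
  G_z(\omega')-G_z(\omega)&\leq2n^{-1/4}|U|&&\text{if }\omega'\leq\omega.
\end{aligned}
\end{equation}
In each line the left side is at most the sum of $v(C)$ over the $z$-clusters $C$ of the
smaller configuration which are not clusters of the larger one. We need only consider
those with $\ell(C)<2n$. For such $C$, let $u(C)\geq1$ be the number of bonds of $U$ with
exactly one endpoint in $C$. Then $\sum_Cu(C)\leq2|U|$, so it is enough to show that
$v(C)\leq n^{-1/4}u(C)$. If $\ell(C)<m$, this holds because
$v(C)\leq dm/n\leq n^{-1/4}$. If $\ell(C)\geq m$, we must be in the second line, since
$\omega$ is good. Closing those $u(C)$ bonds in $\omega$ then makes $C$ a cluster, so
$u(C)>s$ and $v(C)\leq1\leq n^{-1/4}u(C)$. This proves (\ref{E:lip}).

Suppose $\psi(A)\leq1/2$. By the FKG inequality there is a coupling
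$\omega\leq\omega'$ of $\psi$ and $\psi(\cdot\mid A)$. Then
\[
  -\cov(1_A,G_z)=\psi(A)\,E\bigl(G_z(\omega)-G_z(\omega')\bigr),\qquad
  \cov(1_A,N_z)=\psi(A)\,E|U|.
\]
The set $U$ is nonempty when $\omega\notin A$, so $E|U|\geq1/2$. By (\ref{E:good}) and
(\ref{E:lip}),
\[
  E\bigl(G_z(\omega)-G_z(\omega')\bigr)\leq2n^{-1/4}E|U|+n^{-1}\leq3n^{-1/4}E|U|,
\]
which gives (\ref{E:local}).

If $\psi(A)>1/2$, take instead $\omega'\leq\omega$ with $\omega'$ of law
$\psi(\cdot\mid A^c)$ and $\omega$ of law $\psi$. Then
\[
  -\cov(1_A,G_z)=\psi(A^c)\,E\bigl(G_z(\omega')-G_z(\omega)\bigr),\qquad
  \cov(1_A,N_z)=\psi(A^c)\,E|U|.
\]
Now $U$ is nonempty when $\omega\in A$, so again $E|U|\geq1/2$. The second line of
(\ref{E:lip}) gives (\ref{E:local}) in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:FKapprox}]
The first inequality is (\ref{E:easy}). For the second, let
$\delta_n=3\cdot6^d(1+\log q)n^{-1/4}$, and suppose that
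$[\lambda,\lambda+\delta_n]\subset I$. For increasing $A$, Lemma \ref{L:cov} gives
\[
  \frac d{dt}\,\psi_{t,\lambda+(1-t)\delta_n}(A)
  =-(\log q)\cov(1_A,G)-\delta_n\cov(1_A,|\omega|)\leq0 .
\]
Hence $\psi^n_\lambda\preceq\psi^{2n}_{\lambda+\delta_n}$. Define $c_5$ by
$\sum_{j\geq0}\delta_{2^jn}=c_5n^{-1/4}$. Iterating, we get
\[
  \psi^n_\lambda\preceq\psi^{2^jn}_{\lambda+c_5n^{-1/4}}\qquad\text{for all }j.
\]
As $j\to\infty$ with $\Lambda$ fixed, $w_{2^jn}(C)\to1$ for every finite $C$. So the
right side converges to $\phi^1_{\Lambda,\lambda+c_5n^{-1/4}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:FK}]
Let $\lambda<\lambda'$ correspond to $p<p'$. By hypothesis, $[\lambda,\lambda']$ contains
an interval $I=[\lambda_0,\lambda_0+3\ep]$, with $0<\ep\leq1$, lying below $p_c$ or above
$p_s$. Take $n$ large, with $c_5n^{-1/4}\leq\ep$. Let $\mu$ and $\mu'$ be the plus states
for $\Phi^{n,\lambda_0}$ and $\Phi^{n,\lambda_0}+\ep=\Phi^{n,\lambda_0+\ep}$. Letting
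$N\to\infty$ in Proposition \ref{P:FKapprox} gives $\phi^1_{\lambda_0}\preceq\mu$ and
$\mu'\preceq\phi^1_{\lambda_0+2\ep}$. With $\nu$ from Theorem \ref{T:spin}, and using
(F1),
\[
  \phi^1_p\preceq\phi^1_{\lambda_0}\preceq\mu\preceq\nu\preceq\mu'
  \preceq\phi^1_{\lambda_0+2\ep}\preceq\phi^0_{p'} .
\]

If $p\notin[p_c,p_s]$, we can take $\lambda_0=\lambda$ and use the constants belonging to
a single interval $[\lambda,\lambda+3\ep_0]$, where $\ep_0$ does not depend on $p'$. Take
$\ep=\min(\ep_0,(\lambda'-\lambda)/3)$ and $n$ of order $\ep^{-4}$. The range of $\nu$ is
then $O(\ep^{-5}\log(2/\ep))$. Since $\lambda'-\lambda\geq4(p'-p)$, the stated bound
follows.
\end{proof}

For the separated-occurrence inequalities we use the following form of (\ref{E:BK}), due
to Baron and Kahn \cite[Theorem 1]{BaK}. Consider a product measure on a finite product
of finite linearly ordered sets, and events which are all increasing or all decreasing.
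Then the largest number of them which occur disjointly is stochastically dominated by a
sum of independent Bernoulli variables, whose means are the probabilities of the events.

\begin{proof}[Proof of Theorems \ref{T:IsingBK} and \ref{T:FKBK}]
Suppose that $P\preceq\nu\preceq P'$, where $\nu$ is a monotone block factor of range
$\rho<r/2$. Let $A_1,\dots,A_k$ be increasing. Fix a finite $Q\subset\Gamma$, and let
$A_i^Q\subset A_i$ be the event that $A_i$ occurs on $Q$. Let $M_Q$ be the largest number
of the $A_i$ which occur on subsets of $Q$ at mutual distance at least $r$. This is an
increasing function of the configuration, so it is stochastically smaller under $P$ than
under $\nu$.

Under $\nu$, each $A_i^Q$ is an increasing event for finitely many of the underlying
independent variables. If $A_i$ occurs on $\Theta_i\subset Q$, then this event occurs on
the variables attached within distance $\rho$ of $\Theta_i$. For sets $\Theta_i$ at mutual
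distance at least $r$, these sets of variables are disjoint. By the theorem of Baron and
Kahn, $M_Q$ is dominated by a sum of independent Bernoulli variables with means
$\nu(A_i^Q)\leq P'(A_i)$. Letting $Q\uparrow\Gamma$ proves the statement made after
Theorem \ref{T:FKBK}, and in particular
\[
  P(A_1\circ_r\cdots\circ_rA_k)\leq\prod_iP'(A_i).
\]
For decreasing events the argument is the same, with $P$ and $P'$ interchanged.

Theorem \ref{T:FKBK} now follows from Theorem \ref{T:FK}. For Theorem \ref{T:IsingBK},
apply Theorem \ref{T:spin} with $R=1$, $K=8d\beta$ and the increment $2\ep$. If
$2\ep\geq K$, use instead the product measure mentioned after that theorem. Since
$K/2\ep=4dr/(c_3\log r)$, the range is less than $r/2$ provided $c_3$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:graph}]
We may assume $A\cap B\neq\emptyset$. Let $\ep=J/r$, and let $W,W'$ be the exponents in
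(\ref{E:Ising}) for the fields $h$ and $h+\ep$, with partition functions $Z,Z'$. Apply
Lemma \ref{L:entropy} with $\sigma$ of law $\mu_h(\cdot\mid A\cap B)$ and $\sigma'$ of
law $\mu_{h+\ep}$, and let $D=\{x:\sigma_x>\sigma'_x\}$.

For $1\leq j\leq r$, let $\Theta_j$ be the set of vertices at distance less than $j$ from
the set on which $A$ depends. Then $\tau^+[\Theta_j]\in A$ and
$\tau^+[\Theta_j^c]\in B$. Let $\Sigma_j$ be the sum of $J_{xy}$ over edges with
$x\in D\cap\Theta_j$ and $y\in D\setminus\Theta_j$. Checking each term of
(\ref{E:Ising}), we find
\begin{align*}
  W'(\tau^+[\Theta_j])+W'(\tau^+[\Theta_j^c])
    &=W'(\sigma\vee\sigma')+W'(\sigma')-4\Sigma_j,\\
  W'(\sigma\vee\sigma')+W(\sigma\wedge\sigma')
    &\geq W(\sigma)+W'(\sigma')+2\ep|D|.
\end{align*}
Add these, take expectations, and use (\ref{E:ent3}) and (\ref{E:var}). We obtain
\[
  \log Z'(A)+\log Z'(B)+\log Z\geq\log Z(A\cap B)+2\log Z'
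    +E\bigl(2\ep|D|-4\Sigma_j\bigr).
\]
An edge contributes to $\Sigma_j$ for at most one $j$, so
$\sum_{j=1}^r\Sigma_j\leq J|D|/2$. Hence the last expectation is nonnegative for some
$j$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:optimal}]
Let $Q=\{0,\dots,r\}\times\{1,\dots,n\}^{d-1}$ and $a=n^{d-1}$. Let $A$ and $B$ be the
events that all spins are plus on the faces $x_1=0$ and $x_1=r$ of $Q$, respectively.
Then $A\circ_rB=A\cap B$.

With minus boundary conditions, a face on which all spins are plus is surrounded by a
contour of at least $2a$ plaquettes. The Peierls estimate therefore gives, for large
$\beta$,
\[
  \mu^-_0(A)=\mu^-_0(B)\leq\sum_{k\geq2a}(c_8e^{-2\beta})^k
  \leq2(c_8e^{-2\beta})^{2a}.
\]
Under $\mu^-_{-\ep}$ each spin is minus with probability at least $1/2$. By the FKG
inequality, both faces are entirely minus with probability at least $4^{-a}$. Reversing
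all spins in $Q$ maps this event to $A\cap B$. As $n\to\infty$, the number of bonds
leaving $Q$ is $(2+o(1))a$, so
\[
  \mu^-_{-\ep}(A\cap B)\geq
  4^{-a}\exp\bigl(-(4\beta+o(1))a-2\ep(r+1)a\bigr).
\]
Since $\ep(r+1)\leq\beta$, the logarithm of the ratio in the proposition is at least
$(2\beta-\log4-4\log c_8-o(1))a$. For large $\beta$ this tends to infinity with $n$.
\end{proof}

\end{document}
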